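\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}

\title[Gy\'arf\'as--Sumner up to a polylogarithmic factor]{The Gy\'arf\'as--Sumner Conjecture up to a Polylogarithmic Factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every forest $F$ and every integer $r\ge 2$, each $n$-vertex graph with clique number at most $r$ and no induced copy of $F$ has chromatic number at most $(\log n)^{O(1)}$. This improves the bound $n^{o(1)}$ of Nguyen, Scott and Seymour, and establishes the Gy\'arf\'as--Sumner conjecture up to a polylogarithmic factor. We deduce that, for small $\e>0$, such a graph can be partitioned into $(\log (1/\e))^{O(1)}$ sets $S$, each inducing maximum degree at most $\e|S|$. Gir\~ao and Insley obtained a bound polynomial in $1/\e$ when only the clique is excluded. Polynomially many sets can be necessary if $F$ is replaced by any graph with a cycle.
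\end{abstract}

\maketitle

\section{Introduction}

A graph $G$ is \textit{$H$-free} if none of its induced subgraphs is a copy of $H$. Suppose that $G$ is $H$-free and has no large clique. How many stable sets are needed to cover it? When $H$ contains a cycle, the answer can be very large. Erd\H{o}s~\cite{Erdos} showed that, for some $c=c(H)>0$, there are arbitrarily large $n$-vertex graphs of girth greater than $|H|$ whose stable sets have size at most $n^{1-c}$, and these graphs are both triangle-free and $H$-free. A central conjecture of structural graph theory, due independently to Gy\'arf\'as~\cite{Gyarfas75} and Sumner~\cite{Sumner}, asserts that forests behave in the opposite way.

\begin{conjecture}\label{GS}
For every forest $F$ and every integer $r\ge 2$, there is a constant $C$ such that every $F$-free graph with clique number at most $r$ has chromatic number at most $C$.
\end{conjecture}

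Conjecture~\ref{GS} is known for paths~\cite{Gyarfas87}, trees of radius two~\cite{KP}, subdivided stars~\cite{Scott}, certain trees of radius three~\cite{KZ}, and a few other special families; see the survey~\cite{survey}. For an arbitrary forest, one may instead let the bound grow with the number of vertices, and ask how slowly it can be made to grow. In this direction, Nguyen, Scott and Seymour~\cite{NSS} proved the following.

\begin{theorem}[Nguyen, Scott and Seymour]\label{near-linear}
For every forest $F$ and every integer $r\ge 2$, every $n$-vertex $F$-free graph with clique number at most $r$ has a stable set of size $n^{1-o(1)}$, and hence has chromatic number $n^{o(1)}$.
\end{theorem}

The factor lost in their proof has the form $2^{O((\log n)^{1-c})}$, where $c>0$ depends on $F$ and $r$. (We write $\log$ for the binary logarithm.) They also found stable sets of linear size when $F$ belongs to a family of trees called multibrooms, and Tomon~\cite{Tomon} recently proved an almost linear bound in the wider setting of degree-bounded classes. To our knowledge, Theorem~\ref{near-linear} is the strongest result available for a general forest. Our main theorem reduces the loss to a power of $\log n$.

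\begin{theorem}\label{colouring}
For every forest $F$ and every integer $r\ge 2$, there is a constant $C>0$ such that every $F$-free graph with $n\ge 2$ vertices and clique number at most $r$ has chromatic number at most $C(\log n)^{C}$. If $F$ is a tree of radius $h\ge 1$, then the exponent may be taken to be $h^{r-1}$.
\end{theorem}

\bigskip

There is a second way to relax Conjecture~\ref{GS}, in which the number of vertices plays no role. Call a set $S\subseteq V(G)$ \textit{$\e$-sparse} if no vertex of $S$ has more than $\e|S|$ neighbours in $S$. Strengthening a theorem of R\"odl~\cite{Rodl}, Chudnovsky, Scott, Seymour and Spirkl~\cite{CSSS} proved that for fixed $H$ and $\e$, every $H$-free graph $G$ has a partition into boundedly many sets, each $\e$-sparse in $G$ or in its complement. Fox, Nguyen, Scott and Seymour~\cite{FNSS} asked whether the number of sets can be polynomial in $1/\e$, and Gir\~ao and Insley~\cite{GI} showed that it can when $H$ is complete.

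\begin{theorem}[Gir\~ao and Insley]\label{GI theorem}
Let $r\ge 2$ be an integer. For $0<\e\le 1/2$, every graph with clique number at most $r$ has a partition into at most $(1/\e)^{O_r(1)}$ sets, each $\e$-sparse.
\end{theorem}

When $\e<1/|G|$, an $\e$-sparse set is simply a stable set. The graphs of Erd\H{o}s therefore show that a power of $1/\e$ is needed in Theorem~\ref{GI theorem}, even if we also exclude a fixed graph containing a cycle. For the same reason, Conjecture~\ref{GS} says exactly that excluding a forest removes the dependence on $\e$. We show that it reduces this dependence exponentially.

\begin{theorem}\label{partition}
For every forest $F$ and every integer $r\ge 2$, there is a constant $C>0$ such that for all $0<\e\le 1/2$, every $F$-free graph with clique number at most $r$ has a partition into at most $C(\log (1/\e))^{C}$ sets, each $\e$-sparse.
\end{theorem}

\section{Proofs}

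For a set $X$ of vertices in a graph $G$, let $e(X)$ be the number of edges inside $X$, and let $\alpha(X)$ be the size of a largest stable subset of $X$. The \textit{Hall ratio} $\rho(X)$ is the maximum of $|Y|/\alpha(Y)$ over all nonempty $Y\subseteq X$, with $\rho(\emptyset)=0$. We write $\rho(G)$ for $\rho(V(G))$. Two disjoint sets are \textit{anticomplete} if no edge joins them.

Fix integers $d\ge 2$ and $h,r\ge 1$. Let $T_t$ be the rooted tree of depth $t$ in which every vertex of depth less than $t$ has exactly $d$ children, and put $T=T_h$ and $\tau=|T|$. Call a graph \textit{admissible} if it is $T$-free and has clique number at most $r$. Constants, including those hidden by the $O$-notation, may depend on $d$, $h$ and $r$.

Both of our theorems will come from the following bound in terms of the maximum degree.

\begin{theorem}\label{main}
There is a constant $C$ such that for all $\Delta\ge 2$, every admissible graph $G$ with maximum degree at most $\Delta$ satisfies
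\[
\rho(G)\le C(\log \Delta)^{h^{r-1}-1}.
\]
\end{theorem}

Here is the idea. We pass to a large set of vertices that is divided into cells, each cell being the neighbourhood in that set of a single outside vertex, its parent. We then thin the set until its degrees are much smaller than the average size of a cell. By induction on the depth, half of what remains can be covered by disjoint copies of a shallower tree, each meeting the cell of its root only in the root. Some parent is adjacent to many of these roots, and because the degrees are small, $d$ of the corresponding trees are pairwise anticomplete. The use of degree reduction to attack this problem goes back to~\cite{NSS}.

We start with the thinning, for which we need the following lemma from~\cite[Lemma 2.3]{GI}.

\begin{lemma}\label{GI lemma}
For $0<\zeta\le 1$, every graph $G$ with clique number at most $r$ has a $\zeta$-sparse set of size at least $\zeta^{r-1}|G|$.
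\end{lemma}

It will be convenient to have a version in which all vertices are treated equally.

\begin{lemma}\label{thin}
Let $0<\zeta\le 1$ and $p=\zeta^r$, and let $Q$ be a nonempty set of vertices in a graph with clique number at most $r$. Then there is a random set $Q^*\subseteq Q$ which contains each vertex of $Q$ with probability $p$, and satisfies $\E\, e(Q^*)\le 2\zeta p^2|Q|^2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{GI lemma} repeatedly, for as long as at least $\zeta|Q|$ vertices remain. This partitions $Q$ into $\zeta$-sparse sets $S_1,\dots,S_k$, each of size at least $p|Q|$, and a set $L$ with $|L|<\zeta|Q|$. Select at most one index at random, so that $i$ is selected with probability $|S_i|/|Q|$. If $i$ is selected, put each vertex of $S_i$ into $Q^*$ independently with probability $p|Q|/|S_i|$. Independently of this and of each other, put the vertices of $L$ into $Q^*$ with probability $p$.

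Every vertex lies in $Q^*$ with probability $p$. An edge between two different sets $S_i$ never survives, an edge meeting $L$ survives with probability $p^2$, and an edge inside $S_i$ survives with probability $p^2|Q|/|S_i|$. Hence
\[
\E\, e(Q^*)\le p^2|L||Q|+\sum_{i=1}^k \frac{p^2|Q|}{|S_i|}\cdot\frac{\zeta|S_i|^2}{2}\le 2\zeta p^2|Q|^2.\qedhere
\]
\end{proof}

The next lemma says that a roughly regular $T$-free graph has a dense spot whose size is comparable to its degree. It is in the spirit of the theorem of Kierstead and Penrice~\cite{KP} that $T$-free graphs of large average degree contain large complete bipartite subgraphs.

\begin{lemma}\label{spot}
There are constants $0<\eta<1$ and $s_0$ such that the following holds for all $s\ge s_0$. If $G$ is a nonempty $T$-free graph with maximum degree at most $s$ and at least $s|G|/64$ edges, then some set $Q\subseteq V(G)$ has $|Q|\le 2s$ and $e(Q)\ge \eta s^2$.
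\end{lemma}

\begin{proof}
Put $\delta=1/64$, $\eta=\delta^2/(4\tau^2)$ and $s_0=2\tau^2/\delta$, and suppose that there is no such $Q$. Taking $Q=N(u)\cup N(v)$, we see that for any vertices $u$ and $v$, possibly equal,
\begin{equation}\label{few}
|\{(x,y)\in N(u)\times N(v): xy\in E(G)\}|<2\eta s^2.
\end{equation}

Let $J$ be a nonempty induced subgraph of $G$ with minimum degree at least $\delta s$. Define a random map $\phi:V(T)\to V(J)$ by sending the root to a fixed vertex, and sending each other vertex to a uniformly random neighbour in $J$ of the image of its parent, all choices being independent. Then $\phi$ maps edges to edges.

Let $a$ and $b$ be distinct vertices of $T$, named so that $b$ is not an ancestor of $a$, and let $b'$ be the parent of $b$. Since $\phi(b)$ may be chosen after $\phi(a)$, the probability that $\phi(a)=\phi(b)$ is at most $1/(\delta s)$. Now suppose that $a\ne b'$. We claim that $\phi(a)$ and $\phi(b)$ are adjacent with probability at most $2\eta/\delta^2$.

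If $a$ is not an ancestor of $b$, reveal $\phi$ outside the subtrees rooted at $a$ and $b$. Then $(\phi(a),\phi(b))$ is uniformly distributed on $N_J(u)\times N_J(v)$, where $u$ and $v$ are the images of the two parents, and the claim follows from~\eqref{few}. If $a$ is an ancestor of $b$, reveal $\phi$ outside the subtree rooted at $b'$. Let $u$ be the image of the parent of $b'$, and let $v=\phi(a)$. The pair $(\phi(b'),\phi(b))$ takes each value with probability at most $1/(\delta s)^2$, and if $\phi(b)$ is adjacent to $v$ then this pair is counted in~\eqref{few}. So the claim holds here too.

The probability that $\phi$ fails to give an induced copy of $T$ is therefore at most $\binom{\tau}{2}\big(1/(\delta s)+2\eta/\delta^2\big)<1$, a contradiction.
\end{proof}

Define the \textit{density} of a nonempty set $X$ to be $e(X)/|X|^2$. By thinning many dense spots at once, we can lower the density by a constant factor at a constant cost, however small the density already is.

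\begin{lemma}\label{decrement}
There is a constant $0<c<1$ such that every nonempty admissible graph $G$ has a set $X$ with $|X|\ge c|G|$ whose density is at most $1-c$ times that of $V(G)$.
\end{lemma}

\begin{proof}
Let $G$ have $n$ vertices and $e$ edges; we may assume that $e>0$. Put $s=8e/n$, and let $Y$ be the set of vertices of degree at most $s$, so that $|Y|\ge 3n/4$. If $e(Y)\le e/4$, then the density of $Y$ is at most $4/9$ times that of $V(G)$. If $s<s_0$, then $Y$ contains a stable set of size at least $|Y|/(s_0+1)$. In both cases we are done, so assume that $e(Y)>e/4$ and $s\ge s_0$.

Take a maximal family of disjoint sets $Q_1,\dots,Q_k\subseteq Y$ with $|Q_i|\le 2s$ and $e(Q_i)\ge\eta s^2$. By Lemma~\ref{spot}, the rest of $Y$ spans at most $sn/64=e/8$ edges. At most $2s^2$ edges meet each $Q_i$, and so $2ks^2\ge e/8$. Thus
\[
\sum_{i=1}^k e(Q_i)\ge \frac{\eta e}{16}.
\]

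Let $\zeta=\eta/16$ and $p=\zeta^r$, and choose $Q_1^*,\dots,Q_k^*$ independently as in Lemma~\ref{thin}. Then $\E\, e(Q_i^*)\le 8\zeta p^2s^2\le p^2e(Q_i)/2$. Let $X$ consist of these sets, together with each vertex outside $Q_1\cup\dots\cup Q_k$ taken independently with probability $p$. An edge which lies in no $Q_i$ survives with probability $p^2$. Writing $\xi=\eta/64$, we obtain
\[
\E\, e(X)\le (1-2\xi)p^2e\qquad\text{and}\qquad \E|X|^2\ge (\E|X|)^2=p^2n^2.
\]
Consequently some outcome satisfies
\[
(1-\xi)\frac{e}{n^2}|X|^2-e(X)\ge \xi p^2e.
\]
For this outcome $|X|\ge p\sqrt{\xi}\,n$, and the density of $X$ is at most $(1-\xi)e/n^2$.
\end{proof}

We will use Lemma~\ref{decrement} in the following form. The point is that the degrees shrink by a much larger factor than the number of vertices does.

\begin{lemma}\label{gap}
For every $M\ge 1$ there is $0<\theta\le 1$, depending only on $M,d,h,r$, with the following property. If $G$ is a nonempty admissible graph with maximum degree at most $s$, then there are $\kappa\ge\theta$ and a set $X$ with $|X|=\kappa|G|$, such that $G[X]$ has maximum degree at most $\kappa s/M$.
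\end{lemma}

\begin{proof}
Let $n=|G|$, and choose $j$ with $(1-c)^j\le 1/(4M)$. The density of $V(G)$ is at most $s/(2n)$, so $j$ applications of Lemma~\ref{decrement} give a set $X_0$ of size at least $c^jn$ and density at most $s/(8Mn)$. Obtain $X$ by deleting the vertices with more than $4e(X_0)/|X_0|$ neighbours in $X_0$. Then $|X|\ge|X_0|/2$, and the maximum degree of $G[X]$ is at most
\[
\frac{4e(X_0)}{|X_0|}\le\frac{s|X_0|}{2Mn}\le\frac{s|X|}{Mn}.
\]
So we may take $\theta=c^j/2$.
\end{proof}

\bigskip

We turn to the construction of the cells. The proof combines a greedy cover with random selection, a standard approach to the unique coverage problem (see~\cite{DFHS}). We add a random colouring, which keeps the new parents away from the cells made one level earlier.

\begin{lemma}\label{stars}
Let $G$ have maximum degree at most $\Delta\ge 2$, and put $m=\lfloor\log\Delta\rfloor+1$. Let $Y\subseteq V(G)$ be nonempty with $|Y|\ge 2\alpha(Y)$, and let $\cP$ be a partition of $Y$ into stable sets. Then there are $s>0$ and nonempty sets $A,B\subseteq Y$ such that
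\begin{itemize}
\item no member of $\cP$ meets both $A$ and $B$;
\item every vertex of $B$ has exactly one neighbour in $A$, and at most $s$ neighbours in $B$;
\item $|B|\ge |Y|/(256m)$ and $|B|\ge s|A|/256$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose vertices $z_1,z_2,\dots$ of $Y$ in turn, as follows. Let $z_k$ have as many neighbours as possible in $Y\setminus(N_1\cup\dots\cup N_{k-1})$, and let $N_k$ be the set of these neighbours; stop when this set would be empty. The vertices of $Y$ left uncovered form a stable set, so the sets $N_k$ cover at least half of $Y$.

Each $N_k$ has size between $1$ and $\Delta$. Hence there is $s\in\{2,4,\dots,2^m\}$ such that the union $U$ of those $N_k$ with $s/2\le|N_k|<s$ has size at least $|Y|/(2m)$. Let $A_0$ be the set of the corresponding vertices $z_k$, so that $s|A_0|\le 2|U|$. When the first of these vertices was chosen, all of $U$ was still uncovered. It follows that every vertex of $Y$ has fewer than $s$ neighbours in $U$. In particular, there are at most $2|U|$ adjacent pairs in $A_0\times U$, and so at least half of the vertices of $U$ have between one and four neighbours in $A_0$.

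Colour each member of $\cP$ red or blue with equal probability, and mark each vertex of $A_0$ with probability $1/2$, all independently. Let $A$ be the set of marked red vertices, and let $B$ be the set of blue vertices of $U$ with exactly one neighbour in $A$. The first two bullets then hold.

Suppose that $v\in U$ has between one and four neighbours in $A_0$, and let $z$ be one of them. As the members of $\cP$ are stable, $v$ and $z$ lie in different members. So with probability at least $2^{-6}$, the vertex $v$ is blue, $z$ is red, and $z$ is the only marked neighbour of $v$. In this case $v\in B$. Thus some outcome has $|B|\ge|U|/128$, which gives the third bullet.
\end{proof}

Given a partition $\cP$ of a set $X\subseteq V(G)$, say that an induced copy of $T_t$ in $G[X]$ is \textit{$\cP$-separated} if the member of $\cP$ containing its root contains none of its other vertices. The following lemma is the heart of the paper.

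\begin{lemma}\label{key}
There are constants $C_1,\dots,C_h\ge 1$ with the following property. Let $G$ be an admissible graph with maximum degree at most $\Delta\ge 2$, and put $m=\lfloor\log\Delta\rfloor+1$. Let $K\ge 1$ satisfy $\rho(N(v))\le K$ for every vertex $v$. Suppose that $1\le t\le h$, that $\cP$ is a partition of a set $X\subseteq V(G)$ into sets of Hall ratio at most $K$, and that
\[
\rho(X)>C_tm^{t-1}K^t.
\]
Then $G[X]$ contains a $\cP$-separated copy of $T_t$.
\end{lemma}

\begin{proof}
Let $M=1024\tau^2d$, and let $\theta$ be given by Lemma~\ref{gap}. Let $C_1$ be the Ramsey number $R(d,r+1)$, and define $C_t=512C_{t-1}/\theta$ for $2\le t\le h$. We use induction on $t$.

Choose a nonempty set $X_0\subseteq X$ with $|X_0|>C_tm^{t-1}K^t\alpha$, where $\alpha=\alpha(X_0)$. For each $P\in\cP$ take a largest stable subset of $P\cap X_0$, and let $Y$ be the union of these subsets. Then $\cP$ restricts to a partition of $Y$ into stable sets, and
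\[
|Y|\ge |X_0|/K>C_tm^{t-1}K^{t-1}\alpha.
\]

If $t=1$, then $|Y|>C_1\alpha(Y)$, so some $z\in Y$ has at least $C_1$ neighbours in $Y$. Some $d$ of these are pairwise nonadjacent, and none lies in the same member of $\cP$ as $z$. This gives the required copy of $T_1$.

Now let $t\ge 2$. Since $|Y|\ge 2\alpha(Y)$, we may take $s$, $A$ and $B$ as in Lemma~\ref{stars}. By Lemma~\ref{gap} applied to $G[B]$, there are $\kappa\ge\theta$ and $B'\subseteq B$ with $|B'|=\kappa|B|$, such that $G[B']$ has maximum degree at most $\sigma=\kappa s/M$. The two lower bounds on $|B|$ become
\begin{equation}\label{size}
|B'|>2C_{t-1}m^{t-2}K^{t-1}\alpha\qquad\text{and}\qquad |B'|\ge \frac{M\sigma|A|}{256}.
\end{equation}
In particular $|B'|>\alpha$, so $B'$ is not stable, and hence $\sigma\ge 1$.

The nonempty sets among $N(z)\cap B'$, for $z\in A$, form a partition $\cQ$ of $B'$ into sets of Hall ratio at most $K$. Let $\cF$ be a maximal family of pairwise vertex-disjoint $\cQ$-separated copies of $T_{t-1}$ in $G[B']$.

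\medskip

\noindent\textbf{Claim 1:} The members of $\cF$ cover at least half of $B'$.

\noindent\textbf{Proof:} Let $L$ be the set of uncovered vertices. By the maximality of $\cF$ and the inductive hypothesis, applied to the restriction of $\cQ$ to $L$, we have $\rho(L)\le C_{t-1}m^{t-2}K^{t-1}$. Since $L\subseteq X_0$, it follows from~\eqref{size} that $|L|\le\rho(L)\alpha\le|B'|/2$.

\medskip

\noindent\textbf{Claim 2:} Some $z\in A$ is adjacent to the roots of $d$ pairwise anticomplete members of $\cF$.

\noindent\textbf{Proof:} Claim 1 and~\eqref{size} give $|\cF|\ge|B'|/(2\tau)\ge M\sigma|A|/(512\tau)$. Every root has a neighbour in $A$, so some $z\in A$ is adjacent to the roots of at least $M\sigma/(512\tau)$ members of $\cF$. Each member of $\cF$ sends edges to at most $\tau\sigma$ others. Choosing greedily among the members whose roots are adjacent to $z$, and using $\sigma\ge 1$, we find at least
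\[
\frac{M\sigma}{512\tau(\tau\sigma+1)}\ge\frac{M}{1024\tau^2}=d
\]
that are pairwise anticomplete.

\medskip

Take $z$ and $d$ trees as in Claim 2. The root of each tree lies in the member $N(z)\cap B'$ of $\cQ$. As the tree is $\cQ$-separated, its root is its only vertex adjacent to $z$. So $z$ and these trees together induce a copy of $T_t$ rooted at $z$. All of its vertices other than $z$ lie in $B$, while $z\in A$, and no member of $\cP$ meets both sets. The copy is therefore $\cP$-separated.
\end{proof}

\bigskip

Theorems~\ref{main} and~\ref{colouring} now follow quickly.

\begin{proof}[Proof of Theorem~\ref{main}]
We use induction on $r$. If $r=1$ then $G$ has no edges and $\rho(G)\le 1$. Let $r\ge 2$. Every neighbourhood in $G$ is $T$-free and has clique number at most $r-1$. So it has Hall ratio at most $K=C'(\log\Delta)^{h^{r-2}-1}$, for a suitable constant $C'\ge 1$. Apply Lemma~\ref{key} with $t=h$ to the partition of $V(G)$ into singletons. Since $G$ is $T$-free,
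\[
\rho(G)\le C_h(2\log\Delta)^{h-1}K^h=O\big((\log\Delta)^{h^{r-1}-1}\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{colouring}]
Every forest is an induced subgraph of a tree, and every tree of radius at most $h$ is an induced subgraph of $T_h$ when $d$ is large enough. So we may assume that the given graph $G$ is admissible. Repeatedly remove a largest stable set. Each step removes at least a $1/\rho(G)$ proportion of the remaining vertices, and so the number of steps is at most $\rho(G)\ln n+1$. Now apply Theorem~\ref{main} with $\Delta=n$.
\end{proof}

\bigskip

It remains to prove Theorem~\ref{partition}. We recall the Chernoff--Hoeffding bounds.

\begin{lemma}\label{chernoff}
Let $Z$ have the binomial distribution with parameters $M$ and $p$, and let $\delta>0$. Then
\[
\mathbb{P}(Z\ge 2pM)\le e^{-pM/3}\qquad\text{and}\qquad\mathbb{P}(|Z-pM|\ge\delta M)\le 2e^{-2\delta^2M}.
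\]
\end{lemma}

We first find a single large sparse set, by sampling and the container argument of Kleitman and Winston~\cite{KW}. Buci\'c, Fox and Pham~\cite{BFP} passed from stable sets to sparse sets in a similar way.

\begin{lemma}\label{one set}
For all sufficiently small $\gamma>0$, every admissible graph $G$ has a $\gamma$-sparse set of size at least $|G|/(\log(1/\gamma))^{O(1)}$.
\end{lemma}

\begin{proof}
Let $n=|G|$ and $M=\lceil\gamma^{-3}\rceil$. By Theorem~\ref{main}, there is $\theta=(\log(1/\gamma))^{-O(1)}$ such that every admissible graph $J$ with at most $M^2$ vertices has a stable set of size at least $\theta|J|$. So we may assume that $n>M^2$. Since $\gamma\le\theta/4$, it is enough to find a set of size at least $\theta n/4$ inducing maximum degree at most $\gamma^2n$. Suppose that there is none.

Fix an ordering of $V(G)$. Given a stable set $I$, start with $W=V(G)$ and $\Phi=\emptyset$, and repeat the following while $|W|\ge\theta n/4$. Let $v$ be the first vertex of maximum degree in $G[W]$. If $v\in I$, add $v$ to $\Phi$, and delete $v$ and its neighbours from $W$. Otherwise delete only $v$. Write $W(I)$ for the final set $W$. Every addition to $\Phi$ deletes more than $\gamma^2n$ vertices, so $|\Phi|\le\gamma^{-2}$. The procedure runs identically on $I$ and on $\Phi$, and so $I\subseteq\Phi\cup W(\Phi)$.

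Choose $v_1,\dots,v_M\in V(G)$ independently and uniformly at random. They are distinct with probability more than $1/2$. Fix a set $\Lambda$ of at most $\gamma^{-2}$ indices, and let $\Phi=\{v_i:i\in\Lambda\}$. By Lemma~\ref{chernoff}, the probability that $\Phi$ is stable and that $v_i\in W(\Phi)$ for at least $\theta M/2$ indices $i\notin\Lambda$ is at most $e^{-\theta M/12}$. There are at most $(M+1)^{\gamma^{-2}}$ choices for $\Lambda$, and $\theta M\ge\gamma^{-5/2}$. So, with positive probability, the sample consists of $M$ distinct vertices and none of these events occurs. Every stable set in the sample then has size less than $\gamma^{-2}+\theta M/2\le\theta M$, a contradiction.
\end{proof}

Removing such sets one at a time leaves a small remainder, which has to be absorbed. For this we need to know that there are few essentially different neighbourhoods. Recall that a family of sets \textit{shatters} a set $I$ if every subset of $I$ is the intersection of $I$ with a member of the family. Its \textit{VC-dimension} is the largest size of a set that it shatters. The next lemma is well known (compare~\cite{BLLPT}), and we include the short argument.

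\begin{lemma}\label{VC}
There is a constant $D\ge 1$ such that the following hold for every admissible graph $G$ and every nonempty $S\subseteq V(G)$.
\begin{itemize}
\item Some set of $O(1)$ vertices contains a neighbour of every vertex that has at least $|S|/2$ neighbours in $S$.
\item For $0<\gamma\le 1/2$, every $R\subseteq V(G)$ has a subset $Q$ of size $O(\gamma^{-D})$ such that each $v\in R$ has some $q(v)\in Q$ with $|(N(v)\triangle N(q(v)))\cap S|\le\gamma|S|$.
\end{itemize}
\end{lemma}

\begin{proof}
These are the conclusions of the net theorem of Haussler and Welzl~\cite{HW} and the packing theorem of Haussler~\cite{Haussler}, for a family of subsets of $S$ with VC-dimension at most $D$. So it suffices to bound the VC-dimension of the family of neighbourhoods in $G$.

If this family shatters a very large set, then by Ramsey's theorem it shatters a stable set $I$ of size $j$, where $j$ is as large as we like. For each nonempty subset of $I$, choose a vertex whose set of neighbours in $I$ is that subset. These $2^j-1$ vertices lie outside $I$, and by Theorem~\ref{main} they include a stable set $J$ of size at least $2^{j/2}$. By the Sauer--Shelah lemma, the neighbourhoods of the vertices of $J$ shatter some $\tau$-element subset $I'$ of $I$. Identify $I'$ with $V(T)$, and let $(U,W)$ be a bipartition of $T$. For each $w\in W$, choose a vertex of $J$ whose set of neighbours in $I'$ is $N_T(w)\cup\{w\}$. These vertices are distinct, and together with $U$ they induce $T$, a contradiction.
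\end{proof}

Our last tool is a theorem of Scott, Seymour and Spirkl~\cite{SSS} on induced forests in bipartite graphs, which we need only for density $2/3$.

\begin{theorem}\label{bipartite}
There is a constant $0<c\le 1/3$ such that the following holds. If $G$ is a $T$-free graph with bipartition $(V_1,V_2)$ and at most $\frac23|V_1||V_2|$ edges, then there are anticomplete sets $U_1\subseteq V_1$ and $U_2\subseteq V_2$ with $|U_i|\ge c|V_i|$ for $i=1,2$.
\end{theorem}

We can now finish. As in~\cite{GI}, we set aside a very sparse set at the outset, and use it to absorb the leftover vertices.

\begin{proof}[Proof of Theorem~\ref{partition}]
As before, it suffices to treat admissible graphs. We use induction on $r$, the case $r=1$ being trivial. Decreasing $\e$ only strengthens the conclusion on each set, so we may assume that $\e$ is smaller than any given constant. Let $G$ be admissible with $n$ vertices, and write $\lambda=\log(1/\e)$. With $D$ from Lemma~\ref{VC} and $c$ from Theorem~\ref{bipartite}, put
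\[
N=\lceil\e^{-3D}\rceil,\qquad M=\lceil 2(N+2)/c^2\rceil,\qquad\beta=\frac{1}{2M^2}.
\]
Note that $\beta\le\e^2$ and $\log(1/\beta)=O(\lambda)$. By Lemma~\ref{one set}, there is a $\beta$-sparse set $S$ with $|S|\ge n/\lambda^{O(1)}$. If $|S|<1/\beta$, then $n\le\e^{-O(1)}$, and Theorem~\ref{colouring} partitions $G$ into $\lambda^{O(1)}$ stable sets. So assume that $|S|\ge 1/\beta$.

\medskip

\noindent\textbf{Claim 1:} We can partition $V(G)\setminus S$ into $\lambda^{O(1)}$ sets that are $\e$-sparse and a set $R$, such that $|R|\le\e^2|S|$ and every vertex of $R$ has fewer than $|S|/2$ neighbours in $S$.

\noindent\textbf{Proof:} By Lemma~\ref{VC}, the vertices outside $S$ with at least $|S|/2$ neighbours in $S$ can be divided into $O(1)$ sets, each contained in a neighbourhood. Each of these sets has clique number at most $r-1$, so by induction has a partition into $\lambda^{O(1)}$ sets that are $\e$-sparse. From the other vertices outside $S$, repeatedly remove an $\e$-sparse set given by Lemma~\ref{one set}. Each step removes a proportion $\lambda^{-O(1)}$ of those that remain, so after $\lambda^{O(1)}$ steps at most $\e^2|S|$ are left.

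\medskip

Apply the second part of Lemma~\ref{VC} to $R$ with $\gamma=\e^2$. We obtain a set $Q\subseteq R$ with $|Q|\le N$, and a map $q:R\to Q$.

\medskip

\noindent\textbf{Claim 2:} There is a nonempty stable set $S^*\subseteq S$ such that for every $Q'\subseteq Q$, the proportions of $S$ and of $S^*$ with no neighbour in $Q'$ differ by at most $c/2$.

\noindent\textbf{Proof:} Choose $M$ vertices of $S$ independently and uniformly at random. The probability that two of them are equal or adjacent is at most $\binom M2(1/|S|+\beta)<1/2$. By Lemma~\ref{chernoff}, the probability that the proportions differ by more than $c/2$ for some $Q'$ is at most $2^{N+1}e^{-c^2M/2}<1/2$.

\medskip

\noindent\textbf{Claim 3:} There is a partition $Q=Q_1\cup\dots\cup Q_k$ with $k\le\lambda^{O(1)}$, such that each $Q_i$ is anticomplete to at least $c|S|/2$ vertices of $S$.

\noindent\textbf{Proof:} By Claims 1 and 2, every vertex of $Q$ is adjacent to at most two thirds of $S^*$. Let $Q_0\subseteq Q$ be nonempty. By Theorem~\ref{main}, it has a stable subset of size at least $|Q_0|/\lambda^{O(1)}$. Apply Theorem~\ref{bipartite} to the graph induced on this subset and $S^*$. This gives $Q'\subseteq Q_0$ with $|Q'|\ge|Q_0|/\lambda^{O(1)}$ which is anticomplete to at least $c|S^*|$ vertices of $S^*$. By Claim 2, it is anticomplete to at least $c|S|/2$ vertices of $S$. Since $\log N=O(\lambda)$, we exhaust $Q$ by removing $\lambda^{O(1)}$ such sets.

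\medskip

Choose disjoint sets $S_1,\dots,S_k\subseteq S$ greedily, with $S_i$ anticomplete to $Q_i$ and
\[
|S_i|=\left\lfloor\frac{c|S|}{2k}\right\rfloor\ge 2\e|S|.
\]
The inequality holds because $\e$ is small and $\e|S|\ge 1$. Let $R_i=\{v\in R:q(v)\in Q_i\}$. A vertex of $S_i$ has at most $\beta|S|\le\e^2|S|$ neighbours in $S_i$. A vertex $v\in R_i$ also has at most $\e^2|S|$ neighbours in $S_i$, because $q(v)$ has none. As $|R_i|\le\e^2|S|$, the set $S_i\cup R_i$ induces maximum degree at most $2\e^2|S|\le\e|S_i|$, and so is $\e$-sparse. The rest of $S$ has size at least $|S|/2$, and is therefore $\e$-sparse as well. These $k+1$ sets and the $\e$-sparse sets of Claim 1 form the required partition.
\end{proof}

\section{Concluding remarks}

Theorems~\ref{colouring} and~\ref{partition} show that, among graphs of bounded clique number, excluding a forest makes both the chromatic number and the number of sets in a sparse partition polylogarithmic, while excluding a graph with a cycle can leave them polynomial. Conjecture~\ref{GS} itself remains open, as does the weaker question from~\cite{NSS} of whether these graphs have stable sets of linear size.

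In the proof of Theorem~\ref{main}, a logarithm is lost in only one place: Lemma~\ref{stars} keeps a single dyadic range of cell sizes. To keep all ranges at once, one would need to stop a tree rooted in a small cell from reaching into much larger cells, and we do not know how to do this. Stable sets of linear size would give chromatic number $O(\log n)$. As an intermediate step, we propose that the exponent in Theorem~\ref{colouring} can be made absolute.

\begin{conjecture}
There is an absolute constant $A$ such that, for every forest $F$ and every integer $r\ge 2$, every $n$-vertex $F$-free graph with clique number at most $r$ has chromatic number $O_{F,r}((\log n)^{A})$.
\end{conjecture}

\end{document}
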